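\documentclass[oribibl,orivec]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{microtype}
\usepackage[round,authoryear]{natbib}
\usepackage[hidelinks]{hyperref}

\title{Tensor and Lattice Isomorphism Are in SPP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\spnewtheorem*{namedtheorem}{Theorem}{\bfseries}{\itshape}
\spnewtheorem*{namedlemma}{Lemma}{\bfseries}{\itshape}
\spnewtheorem*{namedcorollary}{Corollary}{\bfseries}{\itshape}
\spnewtheorem*{namedproposition}{Proposition}{\bfseries}{\itshape}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GapP}{\mathrm{GapP}}
\newcommand{\SPP}{\mathrm{SPP}}
\newcommand{\AWPP}{\mathrm{AWPP}}
\newcommand{\PP}{\mathrm{PP}}
\newcommand{\ModP}{\mathrm{Mod}_k\mathrm P}

\begin{document}
\maketitle

\begin{abstract}
We prove that tensor isomorphism over every fixed finite field is in
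\(\SPP\): the answer, zero or one, is a difference of two
\(\#\mathrm P\) functions. The same holds for isomorphism of Euclidean
lattices. Both problems are therefore low for \(\PP\) and lie in \(\ModP\)
for every \(k\ge2\). This extends the theorem of Arvind and Kurur on graph
isomorphism from permutations to changes of basis. For each fixed prime
\(p\), the bound applies to every problem whose witnesses form a coset of
a recognisable subgroup of \(\GL_n(\F_p)\). For cosets of arbitrary finite
groups we prove lowness for \(\PP\), which covers isomorphism of finite
rings. The proofs count Sylow subgroups and their cosets one prime at a
time. They do not use the classification of finite simple groups.
\end{abstract}

\section{Introduction}

A triangle has six isomorphisms onto another triangle and none onto a
path. Division by six turns this count into the answer to the isomorphism
question. In general the divisor is unknown, and a counting machine has no
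general way to divide. Write \(\GapP\) for the differences of
\(\#\mathrm P\) functions. A language is in \(\SPP\) if its characteristic
function is in \(\GapP\). These are exactly the languages that add nothing
to \(\GapP\) as oracles \citep{FFK}. Each such language \(L\) is
\emph{low} for \(\PP\), meaning that \(\PP^L=\PP\), and lies in \(\ModP\)
for every \(k\ge2\).

\citet{KST} proved that graph isomorphism is low for \(\PP\), and
\citet{AK} placed it in \(\SPP\). Both proofs follow a chain of point
stabilisers in \(S_n\) whose indices are at most \(n\). Isomorphism
problems in algebra replace permutations by changes of basis, and there
the chain is missing. For \(n\ge5\), every proper subgroup of
\(\GL_n(\F_2)\) has index at least \(2^n-1\). \citet{AV} and
\citet{Vinod} obtained lowness and \(\SPP\) bounds for solvable black-box
groups, but the automorphism group of an algebraic structure need not be
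solvable.

The central example is \emph{tensor isomorphism}. It asks whether two
arrays over a field become equal after a change of basis in each
direction. Isomorphism problems for algebras, matrix spaces and certain
\(p\)-groups are equivalent to it \citep{GQ}. Over finite fields it lies
in \(\mathrm{NP}\cap\mathrm{coAM}\), and it has been proposed as a basis
for post-quantum cryptography \citep{JQSY}. \emph{Lattice isomorphism}
asks whether two positive definite rational matrices satisfy
\(A=U^{\mathsf T}BU\) for some \(U\in\GL_n(\Z)\). \citet{HR} showed that
it has statistical zero-knowledge proofs. Such bounds do not give lowness
by a relativising argument, since there is an oracle with
\(\mathrm{SZK}\not\subseteq\PP\) \citep{BCHTV}. As far as we know, it has
been open whether either problem is in \(\SPP\), or even whether it is low
for \(\PP\).

\begin{namedtheorem}[Tensors and lattices]
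Tensor isomorphism over any fixed finite field is in \(\SPP\). So is
lattice isomorphism.
\end{namedtheorem}

The proof uses only the fact that isomorphisms form a coset. A
\emph{coset problem} assigns to each input a finite group \(H\) and a set
\(C\) of size zero or \(|H|\), and asks whether \(C\) is nonempty. Elements
are strings of polynomial length, one string per element. Multiplication
in \(H\) and membership in \(H\) and \(C\) must be computable in polynomial
time, possibly with an \(\SPP\) oracle. The input supplies no generators
of \(H\).

\begin{namedtheorem}[Arbitrary groups]
Every coset problem is in \(\AWPP\) and hence is low for \(\PP\). The same
holds for deciding whether \(|H|\) equals a given integer.
\end{namedtheorem}

To test a candidate order \(m\), take each prime \(r\) dividing it and
count the subgroups of \(H\) whose order is the \(r\)-part of \(m\). Give
each subgroup the order of its normaliser as a weight. If \(m\) does not
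divide \(|H|\), one of these counts is zero. If \(m=|H|\), Sylow conjugacy
makes every count equal to \(m\). A proper divisor of \(|H|\) has fewer
binary digits than \(|H|\), and this lets us cancel its contribution.
Subgroups of prime power order were used by \citet{BS} to certify a
divisor of the order. Here the normalisers make the number of
certificates predictable.

A \emph{matrix coset problem} is a coset problem in which
\(H\le\GL_n(\F_p)\), and \(C\) is empty or a left coset of \(H\) in
\(\GL_n(\F_p)\). The dimension \(n\) and the prime \(p\) are computed from
the input in polynomial time.

\begin{namedtheorem}[Matrix groups]
Every matrix coset problem is in \(\ModP\) for all \(k\ge2\). If \(p\) is
bounded by a polynomial in the input length, the problem is in \(\SPP\).
\end{namedtheorem}

The idea behind this theorem comes from the graph canonisation of
\citet{GT}. They call a coset of a Sylow \(s\)-subgroup of \(S_n\) a
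\emph{frame}. Computation within one frame is easy, and the number of
frames is prime to \(s\), so a count of frames survives reduction modulo
\(s\). They also obtain the same index by counting orbit representatives
under the Sylow subgroup together with cosets of their stabilisers. We use
both counts to remove primes from the denominators of the order test. The
orbit count removes the large primes, whose Sylow subgroups in
\(\GL_n(\F_p)\) are diagonalisable. The frame count removes the small
primes. B\'ezout's identity then joins the results into one exact integer
formula.

We first fix the counting classes and show how to compute in a group of
prime power order. We then give the order test. The next two sections
remove the large and the small primes. The final sections treat tensors,
lattices and rings, and state what is left open.

\section{Gaps and weighted counts}

All strings below have length polynomial in the input. Every construction
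is uniform in the input and in its displayed parameters. Malformed
arguments are rejected or given the value zero. For a prime \(r\), write
\(m_r\) for the largest power of \(r\) dividing \(m\), and \(v_r(m)\) for
its exponent.

Call a function or predicate \emph{feasible} if it is computable in
deterministic polynomial time with an oracle in \(\SPP\). We use the
following results of \citet{FFK}. The class \(\GapP\) is closed under
subtraction, under sums indexed by strings, and under products of
polynomially many factors. If \(g\in\GapP\) and \(j\) is polynomially
bounded, then \(\binom gj\in\GapP\). Finally, \(\GapP^{\SPP}=\GapP\). Thus
feasible predicates are in \(\SPP\), and sums of feasible integer functions
are in \(\GapP\).

The next lemma is due to \citet{KST}; see also \citet{AK}.

\begin{namedlemma}[Unique witnesses]
Let \(R\) be a feasible predicate. Suppose that a polynomial-time algorithm
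calls feasible subroutines and asks questions of the form
\(\exists y\,R(u,y)\). If, when answered correctly, it asks only questions
with at most one witness, then it computes a feasible function. The
algorithm may also request the witness.
\end{namedlemma}
\begin{proof}
Clock the algorithm and fix an output bit. Let \(c(u)\) count the witnesses
for \(u\). Weight a sequence of answers by the product of \(c(u)\) for each
positive answer and \(1-c(u)\) for each negative answer. The correct
sequence has weight one. In any other sequence the first wrong answer
contributes a zero factor. Summing over the sequences that lead to output
one expresses the bit in \(\GapP\). A witness is recovered by prefix
search, whose questions again have at most one witness.
\end{proof}

In particular, factoring integers, factoring polynomials over finite
fields, and taking discrete logarithms to a given primitive element are
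feasible. For the first two, the witness is the sorted list of factors,
checked by a deterministic primality or irreducibility test.

A \emph{weighted count} is a function \(\sum_y\rho(z,y)\) of the input
\(z\), where \(\rho\) is feasible and takes rational values. Given a
polynomially bounded \(b\), computable in polynomial time, we call it
\emph{\(b\)-smooth} if no prime above \(b\) divides a denominator of
\(\rho\). Both kinds of count are closed under subtraction, under sums
indexed by strings, and, by distributivity, under products of polynomially
many factors.

A language with characteristic function \(\chi\) is in \(\AWPP\) if, for
every polynomial \(k\), there are \(g\in\GapP\) and a polynomial \(t\) such
that \(2^{-t}g\) lies in \([0,1]\) and within \(2^{-k}\) of \(\chi\). By a
theorem of Li, such languages are low for \(\PP\) \citep[see][]{Fenner}.

\begin{namedlemma}[Clearing denominators]
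If the characteristic function \(\chi\) of a language is a weighted count,
the language is in \(\AWPP\). If the count is \(b\)-smooth, then
\(D\chi\in\GapP\), where \(D=\prod_{s\le b}s^c\) is a product over primes
and \(c\) is a polynomial in the input length.
\end{namedlemma}
\begin{proof}
Put \(\varepsilon=2^{-k-1}\). Rounding each term to polynomially many binary
places gives a sum \(\chi'\) with \(|\chi'-\chi|\le\varepsilon\). Then
\((1-2\varepsilon)(\chi'+\varepsilon)\) has the required form. For the
second statement, let \(c\) bound the bit length of the denominators. Each
\(D\rho(z,y)\) is then a feasible integer.
\end{proof}

\section{Subgroups of prime power order}

In this section \(G\) is a finite group with feasible membership and
multiplication. Its identity and inverses are unique witnesses. The prime
\(r\) is written in binary. The computations are standard ones with
polycyclic generating sequences, of the kind used for solvable groups by
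\citet{Vinod}.

An \emph{\(r\)-sequence} for a subgroup \(K\) is a generating list
\(g_1,\ldots,g_a\) such that \(K_i=\langle g_1,\ldots,g_i\rangle\) has order
\(r^i\) for every \(i\). Put \(K_0=1\). Each \(K_{i-1}\) is normal in
\(K_i\), and each element of \(K\) has a unique expression
\[
             g_a^{e_a}\cdots g_1^{e_1},\qquad 0\le e_i<r .
\]
Membership in \(K\) and the exponents of an element are therefore feasible.
We can also recognise \(r\)-sequences, one term at a time. Once the first
\(i-1\) terms have passed, test that \(g_i\notin K_{i-1}\), that
\(g_i^r\in K_{i-1}\), and that \(g_ig_jg_i^{-1}\in K_{i-1}\) for \(j<i\).

The expressions for these powers and conjugates form a presentation of
\(K\), since the group they present has at most \(r^a\) elements. The
homomorphisms \(K\to\Z/r\Z\) are thus the solutions of an explicit linear
system. If the solution space has dimension \(d\), then \(K\) has
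\((r^d-1)/(r-1)\) subgroups of index \(r\).

\begin{namedlemma}[Intersections]
Let \(K\le G\) be given by an \(r\)-sequence, and let \(L\le G\) have
feasible membership. Then an \(r\)-sequence for \(K\cap L\) is feasible. If
\(Y\) has feasible membership and is empty or a left coset of \(L\), it is
feasible to decide whether \(Y\) meets a given coset \(gK\).
\end{namedlemma}
\begin{proof}
Put \(L_i=K_i\cap L\), and call \(j\) a \emph{pivot} if
\(L_j\ne L_{j-1}\). In that case \([L_j:L_{j-1}]=r\), and \(L\) contains an
element \(h_j\in g_jK_{j-1}\). These elements form an \(r\)-sequence for
\(K\cap L\).

Each left coset of \(L_i\) in \(K\) contains exactly one element whose
exponents vanish at all pivots \(j\le i\). Indeed, right multiplication by
\(y\in K_j\) preserves the exponents above \(j\) and adds the \(j\)th
exponent of \(y\) to \(e_j\) modulo \(r\). We can therefore clear the pivots
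in decreasing order with powers of the \(h_j\). The highest nonzero
exponent of a nonidentity element of \(L_i\) is at a pivot, which gives
uniqueness.

Suppose the pivots up to \(i\) are known. The set \(L\cap g_{i+1}K_i\) is
empty or a left coset of \(L_i\). Ask for an element of it that vanishes at
those pivots. This question has at most one witness. It decides whether
\(i+1\) is a pivot and supplies \(h_{i+1}\). Finally, \(g^{-1}Y\cap K\) is
empty or a left coset of \(L_a\), and one more such question decides which.
\end{proof}

\section{The order of a group}

Fix a coset problem, and let \(\chi\) be its characteristic function. We
want to count subgroups of \(H\), although a subgroup has many generating
sequences. We spread one unit of weight over its descriptions.

A \emph{description scheme} assigns to a prime power \(r^a>1\) a feasible
set \(X(r^a)\) of strings. Each \(x\in X(r^a)\) has a feasible rational
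weight \(w(x)\). It also determines a subgroup \(P_x\le H\) of order
\(r^a\), for which an \(r\)-sequence is feasible. When \(r^a=|H|_r\), we
require that
\[
       \sum_{x:\,P_x=P}w(x)=1
       \qquad\text{for every Sylow \(r\)-subgroup \(P\) of \(H\)}.
\]

For a first scheme, let \(X(r^a)\) consist of all \(r\)-sequences
\(x=(g_1,\ldots,g_a)\) in \(H\). Put \(P_i=\langle g_1,\ldots,g_i\rangle\)
and \(P_x=P_a\). Writing \(\nu(P)\) for the number of subgroups of index
\(r\) in \(P\), set
\begin{equation}\label{eq:weight}
             w(x)=\prod_{i=1}^a\frac1{\nu(P_i)\,(r-1)\,r^{i-1}} .
\end{equation}
Starting from \(P_a\), choose \(P_{i-1}\) uniformly among the subgroups of
index \(r\) in \(P_i\), and choose \(g_i\) uniformly in
\(P_i\setminus P_{i-1}\). Then \(w(x)\) is the probability of obtaining
\(x\). The weights for each subgroup therefore sum to one.

For any scheme and any prime \(r\) dividing an integer \(m\), put
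\[
                 A_r(m)=\sum_{x\in X(m_r)}w(x)\,|N_H(P_x)| .
\]
This is a weighted count, because we can test whether \(h\in H\) conjugates
the generators of \(P_x\) into \(P_x\). If \(m_r\nmid|H|\), the sum is
empty. If \(m=|H|\), there are \([H:N_H(P)]\) Sylow \(r\)-subgroups, all
conjugate to any one of them \(P\). Hence
\begin{equation}\label{eq:sylow}
                           A_r(|H|)=|H| .
\end{equation}

Let \(\ell\) be a polynomial with \(|H|<2^{\ell+1}\). From now on \(m\)
ranges over \(1\le m<2^{\ell+1}\). Let \(\delta(m)\) be one if \(m=|H|\)
and zero otherwise.

\begin{namedlemma}[The order test]
Suppose \(T_r(m)\) is a weighted count, defined for the primes \(r\mid m\),
which is zero when \(m_r\nmid|H|\) and is one when \(m=|H|\). Then
\(\delta(m)\) is a weighted count. It is \(b\)-smooth if \(T_r(m)\) is.
\end{namedlemma}
\begin{proof}
Put \(T(m)=\prod_{r\mid m}T_r(m)\) and
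\(E_j=\sum_{2^j\le m<2^{j+1}}T(m)\). We claim that
\[
       \delta(m)=T(m)\prod_{\lfloor\log_2m\rfloor<j\le\ell}(1-E_j).
\]
Let \(j_0=\lfloor\log_2|H|\rfloor\). The value \(T(m)\) is zero unless
\(m\) divides \(|H|\), and every proper divisor is at most
\(|H|/2<2^{j_0}\). So \(T(m)=\delta(m)\) for \(m\ge2^{j_0}\). It follows
that \(E_{j_0}=1\) and that \(E_j=0\) for \(j>j_0\). For \(m\ge2^{j_0}\) the
displayed product over \(j\) is one. For smaller \(m\) it contains the
factor \(1-E_{j_0}=0\).
\end{proof}

For example, take \(H=S_3\) and \(T_r(m)=A_r(m)/m\). There are three
subgroups of order two, each its own normaliser, and one normal subgroup
of order three. Thus \(T(6)=1\) and \(T(4)=T(5)=T(7)=0\). The false
candidate two has \(T(2)=3\), and the factor \(1-E_2\) removes it.

\begin{proof}[Arbitrary groups]
By \eqref{eq:sylow} the order test applies with \(T_r(m)=A_r(m)/m\). Hence
\(\delta(m)\) is a weighted count, and so is
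\begin{equation}\label{eq:answer}
                   \chi=\sum_m\delta(m)\,\frac{|C|}m .
\end{equation}
The lemma on clearing denominators puts both languages in \(\AWPP\).
\end{proof}

\section{Division by the large primes}

Now fix a matrix coset problem with \(p\) polynomially bounded. Put
\(b=\max(p,n^2)\). Call a prime \emph{small} if it is at most \(b\), and
\emph{large} otherwise. Large primes enter the denominators in two ways:
through the numbers \(\nu(P)\) in \eqref{eq:weight}, and through division by
\(m\). We remove them in that order. Only candidates \(m\) dividing
\(|\GL_n(\F_p)|\) matter, and we assign the value zero to all others.

We need the fields \(\F_{p^d}\), for \(d\le n\), with primitive elements. In
deterministic time polynomial in \(p\) and \(d\), one can construct an
irreducible polynomial of degree \(d\) over \(\F_p\) \citep{Shoup90} and a
list of elements of the resulting field that contains a primitive element
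\citep{Shoup92}. Factoring \(p^d-1\) lets us select the first primitive
element on the list. These fields and elements are therefore feasible.

\subsection{Descriptions that respect conjugation}

A matrix group of order \(r^a\) may have exponentially many subgroups of
index \(r\). When \(r\ne p\), its representation singles out a few of them.

Let \(P\le\GL_n(\F_p)\) be a nontrivial \(r\)-group with \(r\ne p\). We
define a module \(W_P\) as follows. If \(P\) is nonabelian, \(W_P\) is the
space of \(n\times n\) matrices over \(\F_p\) under conjugation. If \(P\) is
abelian of exponent \(r^t\), then \(W_P=\F_p^n\), with \(g\) acting as
\(g^{r^{t-1}}\). Call a subgroup of index \(r\) \emph{visible} in \(P\) if
it fixes a vector of \(W_P\) that \(P\) does not fix.

\begin{namedlemma}[Visible subgroups]
The number of visible subgroups of \(P\) is between \(1\) and \(n^2\). Given
\(r\)-sequences, it is feasible to test visibility and to compute this
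number.
\end{namedlemma}
\begin{proof}
\emph{The upper bound.} By Maschke's theorem \(W_P\) is a direct sum of at
most \(n^2\) irreducible modules. A subgroup \(M\) of index \(r\) is normal,
so its fixed space in each summand is zero or the whole summand. Hence
\(M\) is visible exactly when it is the kernel of the action on a summand.

\emph{Existence.} If \(P\) is abelian, its image on \(W_P\) is a nontrivial
elementary abelian group. On a nontrivial irreducible summand the image is
cyclic, so the kernel has index \(r\).

If \(P\) is nonabelian, decompose the natural module over the algebraic
closure of \(\F_p\). On some irreducible summand the image \(\bar P\) is
nonabelian. Choose \(y\in\bar P\) whose class in \(\bar P/Z(\bar P)\) is
central and has order \(r\). By Schur's lemma \(Z(\bar P)\) consists of
scalars. Thus \(gyg^{-1}=\lambda(g)y\) for a linear character \(\lambda\) of
\(P\). This character has order \(r\), because \(y^r\) is central and \(y\)
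is not. Extend \(y\) by zero on the other summands. The resulting matrix is
fixed by \(\ker\lambda\) and not by \(P\). Extension of scalars preserves
the dimensions of fixed spaces, so \(\ker\lambda\) is visible.

\emph{Computation.} From generators we can tell whether \(P\) is abelian,
find its exponent if it is, and compare fixed spaces by Gaussian
elimination. Each subgroup of index \(r\) is the kernel of exactly one
homomorphism to \(\Z/r\Z\) whose first nonzero value on the given sequence
is one. The intersection lemma gives generators of that kernel. Counting
the homomorphisms with visible kernel shows that the number \(\nu\) of
visible subgroups is in \(\GapP\). For \(0\le j\le n^2\), the \(\GapP\)
function
\[
                    \binom\nu j\binom{n^2-\nu}{n^2-j}
\]
is one if \(\nu=j\) and zero otherwise. So \(n^2+1\) queries to \(\SPP\)
determine \(\nu\).
\end{proof}

\begin{namedlemma}[Invariant descriptions]
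There is a description scheme for the prime powers dividing
\(|\GL_n(\F_p)|\) with the following properties. Descriptions are tuples of
\(n\times n\) matrices over \(\F_p\), and the denominators of their weights
have only small prime factors. Conjugation by \(h\in H\) preserves each set
\(X(r^a)\) and the weights, and \(P_{hxh^{-1}}=hP_xh^{-1}\). If \(r\) is
large, a basis diagonalising \(P_x\) over some \(\F_{p^d}\) with \(d\le n\)
is feasible.
\end{namedlemma}
\begin{proof}
By a \emph{splitting} over a field we mean a tuple
\((\pi_1,\ldots,\pi_k)\) of nonzero idempotent matrices with sum \(1\) and
with \(\pi_i\pi_j=0\) for \(i\ne j\). There are three cases.

\emph{A small prime \(r\ne p\).} Use the \(r\)-sequences in \(H\) for which
each \(P_{i-1}\) is visible in \(P_i\). Use the weights \eqref{eq:weight},
with \(\nu\) now counting visible subgroups. Since \(1\le\nu\le n^2\), the
random process is still defined and its denominators have only small prime
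factors.

\emph{The prime \(p\).} For a splitting \(x\) over \(\F_p\), let \(V_i\) be
the image of \(\pi_i+\cdots+\pi_k\), and put \(V_{k+1}=0\). Define
\[
       K_x=\{g:(g-1)V_i\subseteq V_{i+1}\text{ for all }i\le k\},
       \qquad P_x=H\cap K_x .
\]
In a basis adapted to the splitting, \(K_x\) is a block unitriangular group.
Its elementary matrices with off-diagonal entry one, listed by decreasing
distance between the two blocks, form a \(p\)-sequence. The intersection
lemma then gives a \(p\)-sequence for \(P_x\). Write \([V,P]\) for the span
of the vectors \((g-1)v\) with \(g\in P\) and \(v\in V\). When \(V\) is
\(P\)-invariant, it is enough to let \(g\) range over generators. Admit
\(x\) to \(X(p^a)\) if \(|P_x|=p^a\) and \([V_i,P_x]=V_{i+1}\) for all
\(i\le k\). Give it weight \(1/|K_x|\).

Let \(P\) be a Sylow \(p\)-subgroup of \(H\). The rules \(V_1=\F_p^n\) and
\(V_{i+1}=[V_i,P]\) define a flag that descends strictly to zero. Every
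description of \(P\) splits this flag. Conversely, if \(x\) splits it, then
\(H\cap K_x\) is a \(p\)-subgroup of \(H\) containing \(P\), and so equals
\(P\). With \(n_i=\dim V_i/V_{i+1}\), the number of such splittings is
\(p^{\sum_{i<j}n_in_j}=|K_x|\). Their weights sum to one.

\emph{A large prime \(r\).} Let \(d\) be the order of \(p\) modulo \(r\), and
put \(\F=\F_{p^d}\). We have \(d\le n\) because \(r\) divides
\(|\GL_n(\F_p)|\). Every \(r\)-subgroup of \(\GL_n(\F_p)\) is diagonalisable
over \(\F\). Indeed, its irreducible summands over the algebraic closure
have degrees that are powers of \(r\), and \(r>n\), so they have degree one.
An eigenvalue other than \(1\) has degree \(dr^j\le n\) over \(\F_p\) for
some \(j\ge0\), and this forces \(j=0\).

Let \(\mu\) be the Sylow \(r\)-subgroup of \(\F^\times\). For a splitting
\(x\) over \(\F\), define
\[
       K_x=\{\zeta_1\pi_1+\cdots+\zeta_k\pi_k:\zeta_i\in\mu\},
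       \qquad P_x=H\cap K_x .
\]
The primitive element gives a generator of \(\mu\), hence an \(r\)-sequence
for \(K_x\cong\mu^k\). The intersection lemma in \(\GL_n(\F)\) gives one for
\(P_x\). Admit \(x\) to \(X(r^a)\) if \(|P_x|=r^a\) and the \(k\) coordinate
characters are distinct on \(P_x\). Give it weight \(1/k!\), noting that
\(k\le n\).

A description of a Sylow \(r\)-subgroup \(P\) must list the projections onto
its common eigenspaces. Conversely, any ordering \(x\) of these projections
has \(P\le H\cap K_x\), and equality holds because \(K_x\) is an
\(r\)-group. The weights again sum to one. Bases of the images of the
\(\pi_i\) diagonalise \(P_x\). To obtain a tuple over \(\F_p\), write each
\(\pi_i\) as \(d\) matrices in a fixed basis of \(\F\). Conjugation by \(H\)
acts on these matrices separately.

In all three cases the conditions, the weights and the map \(x\mapsto P_x\)
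are defined without reference to a basis of \(\F_p^n\). They therefore
respect conjugation by \(H\).
\end{proof}

\subsection{Counting orbits of a diagonal group}

Order a field with a given primitive element by discrete logarithms, with
zero first. Order vectors lexicographically.

\begin{namedlemma}[Least vectors]
Let \(\F\) be a finite field with a given primitive element. Suppose a group
\(S\), given by an \(s\)-sequence, acts feasibly on \(\F^N\) by diagonal
matrices. Then the least vector in the orbit of a given vector is feasible.
\end{namedlemma}
\begin{proof}
Suppose the first \(j-1\) coordinates of \(v\) have been minimised. The
intersection lemma gives generators of the subgroup of \(S\) that preserves
their values. If \(v_j=0\), there is nothing to do. Otherwise the generators
add known integers to \(\log v_j\) modulo \(|\F|-1\). The extended Euclidean
algorithm finds a product of their powers that minimises \(\log v_j\). Apply
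it and pass to the next coordinate.
\end{proof}

The count \(\beta\) in the next proof adapts the orbit count of
\citet[Section~7.1]{GT}, with least vectors in place of canonical strings.
Write \(H_x\) for the stabiliser of a matrix tuple \(x\) under conjugation.

\begin{namedlemma}[Dividing by the order]
Let \(X\) be a feasible set of matrix tuples over \(\F_p\) that is closed
under conjugation by \(H\). Let \(u(x)\) be a feasible rational weight whose
denominator has only small prime factors. Let \(Y_x\subseteq\GL_n(\F_p)\)
be a feasible set with \(Y_xH_x=Y_x\). Suppose \(u(x)\) and \(|Y_x|\) are
constant on \(H\)-orbits, and put
\[
                       A=\sum_{x\in X}u(x)\,|Y_x| .
\]
These data may depend on \(m\). There is a \(b\)-smooth weighted count that
is zero whenever \(X\) is empty and equals \(A/m\) when \(m=|H|\).
\end{namedlemma}
\begin{proof}
Let \(s\) be a large prime dividing \(m\). Take an invariant description
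\(y\in X(m_s)\) and put \(S=P_y\). Write all matrices in the diagonalising
basis computed from \(y\). Conjugation by \(S\) and right multiplication by
\(S\) are then diagonal actions on the matrix entries. By the preceding
lemma, we can recognise the least member of each orbit of \(S\), or of a
subgroup given by an \(s\)-sequence, in either action.

Let \(\alpha(y)\) count the \(h\in N_H(S)\) that are least in \(hS\). Then
\(\alpha(y)=|N_H(S)|/m_s\). Let \(\beta(y)\) be the sum of \(u(x)\) over the
pairs \((x,g)\) such that \(x\in X\) is least in its \(S\)-orbit and
\(g\in Y_x\) is least in \(gS_x\). Here \(S_x=S\cap H_x\) is computed by the
intersection lemma. The set \(Y_x\) is a union of left cosets of \(S_x\),
and the orbit of \(x\) has \(|S|/|S_x|\) members. Therefore
\[
 \beta(y)=\sum_{x\text{ least}}\frac{u(x)|Y_x|}{|S_x|}
         =\sum_{x\in X}\frac{u(x)|Y_x|}{|S|}=\frac A{m_s}.
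\]
We have carried out both divisions by selecting representatives. Hence
\[
       B_s=\sum_{y\in X(m_s)}w(y)\alpha(y)\beta(y)
       \qquad\text{and}\qquad B_0=mA
\]
are \(b\)-smooth weighted counts. Both vanish when \(X\) is empty. When
\(m=|H|\), equation \eqref{eq:sylow} gives
\[
       B_s=\Bigl(\frac m{m_s}\Bigr)^2\frac Am,
       \qquad B_0=m^2\,\frac Am .
\]
Let \(m'\) be the product of the \(m_r\) over the small primes. The greatest
common divisor of \(m^2\) and the numbers \((m/m_s)^2\), over the large
primes \(s\mid m\), is \((m')^2\). Compute integers \(\lambda_0,\lambda_s\)
with
\[
          \lambda_0m^2+\sum_s\lambda_s(m/m_s)^2=(m')^2 .
\]
The required count is \((\lambda_0B_0+\sum_s\lambda_sB_s)/(m')^2\).
\end{proof}

\begin{namedproposition}[Small denominators]
The characteristic function of a matrix coset problem with polynomially
bounded \(p\) is a \(b\)-smooth weighted count.
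\end{namedproposition}
\begin{proof}
Apply the division lemma to the invariant descriptions \(X=X(m_r)\), with
\(u=w\) and \(Y_x=N_H(P_x)\). Its hypotheses follow from
\(P_{hxh^{-1}}=hP_xh^{-1}\), which in particular gives
\(H_x\le N_H(P_x)\). The result is zero when \(m_r\nmid|H|\), and by
\eqref{eq:sylow} it is one when \(m=|H|\). The order test now shows that
\(\delta(m)\) is \(b\)-smooth.

Apply the lemma again, with \(X\) containing only the empty tuple, with
weight one, and with \(Y_x=C\). This is allowed because \(CH=C\). We obtain a
\(b\)-smooth count that equals \(|C|/m\) when \(m=|H|\). Substitute it for
\(|C|/m\) in \eqref{eq:answer}.
\end{proof}

\section{Frames at the small primes}

The two lemmas in this section hold for every \(p\). Let \(s\) be a prime
written in unary. We enlarge the field so that a Sylow \(s\)-subgroup \(Q\)
of the general linear group has a simple form. Following \citet{GT}, we
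call its left cosets \emph{frames}.

\begin{namedlemma}[One matrix per frame]
It is feasible to construct an extension \(\F_q\) of \(\F_p\) and an
\(s\)-sequence for a Sylow \(s\)-subgroup \(Q\) of \(G=\GL_n(\F_q)\). There
is a feasible set of matrices containing exactly one member of each frame.
\end{namedlemma}
\begin{proof}
If \(s=p\), take \(q=p\) and let \(Q\) be the upper unitriangular group, with
its elementary matrices ordered as before. Right multiplication by \(Q\)
adds combinations of earlier columns to later ones. Select the matrices in
which each column vanishes at the first nonzero position of every earlier
column. Column elimination gives exactly one in each frame.

Suppose \(s\ne p\). Adjoin a primitive \(s\)th root of unity to \(\F_p\), or
a primitive fourth root if \(s=2\), using the first irreducible factor of
the cyclotomic polynomial. Starting from this root, repeatedly extract the
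first \(s\)th root while one exists in \(\F_q\). Each step is a polynomial
factorisation. The last element generates the Sylow \(s\)-subgroup \(\mu\)
of \(\F_q^\times\). Since \(s\mid q-1\), and \(4\mid q-1\) when \(s=2\), we
have \(v_s(q^i-1)=v_s(q-1)+v_s(i)\). Hence \(|G|_s=|\mu|^n\,(n!)_s\).

Arrange the \(n\) coordinates as the leaves of complete \(s\)-ary trees, with
sizes given by the base-\(s\) expansion of \(n\). There are \(v_s(n!)\)
internal nodes. The cyclic shifts of the subtrees below these nodes
generate a Sylow \(s\)-subgroup \(\Pi\) of \(S_n\). Take the monomial group
\(Q=\mu^n\rtimes\Pi\). An \(s\)-sequence for \(\mu^n\), followed by the
shifts with the deepest nodes first, is an \(s\)-sequence for \(Q\).

Right multiplication by \(Q\) scales columns by \(\mu\) and permutes them by
\(\Pi\). Each column has a unique scaling whose first nonzero entry has
order prime to \(s\). The scaled columns are distinct, and we compare them
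as binary strings. Require, at each internal node, that the least column
below the node lie below its first child. Working down from the roots shows
that exactly one arrangement under \(\Pi\) meets this requirement.
\end{proof}

Put \(\iota=[G:Q]\), a feasible integer prime to \(s\). A congruence modulo
\(s\) would be enough for the bound in \(\ModP\). For \(\SPP\) we also need
the quotient by \(s\) to be a count. It comes from the necklace proof of
Fermat's little theorem, which \citet{IP} used to show that \(\#\mathrm P\)
is closed under \(g\mapsto(g^s-g)/s\).

\begin{namedlemma}[Counting frames]
For every matrix coset problem there are \(\GapP\) functions \(\Phi_s\) and
\(N_s\), uniform in \(s\), such that
\[
                        \Phi_s=\chi\cdot(\iota+sN_s).
\]
\end{namedlemma}
\begin{proof}
Regard \(H\) and \(C\) as subsets of \(G\), which acts on frames by left
multiplication. The elements carrying \(gQ\) to \(g'Q\) form the coset
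\((g'g^{-1})(gQg^{-1})\). By the intersection lemma it is feasible to decide
whether this coset meets \(C\), and whether it meets \(H\). Represent each
frame by its selected matrix.

Let \(\Phi_s\) count the tuples \((F_0,\ldots,F_{s-1})\) of frames such that,
for each \(i\ge1\), some element of \(C\) carries \(F_0\) to \(F_i\). If
\(C\) is empty, the count is zero. If \(C=c_0H\), the frames reached from
\(F_0\) form the translate by \(c_0\) of its \(H\)-orbit. Summing over the
\(H\)-orbits \(O\) of frames gives \(\Phi_s=\chi\sum_O|O|^s\).

Let \(N_s\) count the nonconstant \(s\)-tuples of frames that lie in a single
\(H\)-orbit and are least among their cyclic rotations. Since \(s\) is
prime, a nonconstant tuple has \(s\) distinct rotations. Hence
\(sN_s=\sum_O(|O|^s-|O|)\). Finally, \(\sum_O|O|=\iota\).
\end{proof}

For example, \(\GL_2(\F_2)\) has three frames for \(s=2\). A subgroup \(H\)
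of order two has orbits of sizes one and two. When \(C\) is a coset of
\(H\), we get \(\Phi_2=1+4=5\) and \(N_2=1\). The number of witnesses in
\(C\) is even, while the frame count is odd.

\begin{proof}[Matrix groups]
Given \(k\ge2\), choose a prime \(s\mid k\). By the frame count,
\((k/s)\Phi_s\) is nonzero modulo \(k\) exactly when \(\chi=1\). A difference
\(g_1-g_2\) of \(\#\mathrm P\) functions is congruent modulo \(k\) to the
\(\#\mathrm P\) function \(g_1+(k-1)g_2\). The problem is therefore in
\(\ModP\).

Now let \(p\) be polynomially bounded. The proposition on small denominators
and the lemma on clearing them give \(D\chi\in\GapP\), where
\(D=\prod_{s\le b}s^c\). Fix a prime \(s\le b\), and choose \(0<\kappa<s\)
with \(\kappa\iota\equiv1\pmod s\). The function
\[
                     U=\frac{1-\kappa\iota}s-\kappa N_s
\]
is in \(\GapP\), and \(\kappa\Phi_s=\chi\cdot(1-sU)\). Multiplying by
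\(\sum_{0\le i<c}(sU)^i\) turns the right side into
\(\chi\cdot(1-s^cU^c)\). Consequently
\[
  \frac D{s^c}\,\chi
   =\frac D{s^c}\,\kappa\,\Phi_s\sum_{0\le i<c}(sU)^i+(D\chi)\,U^c .
\]
The right side is in \(\GapP\), uniformly in \(s\). The integers \(D/s^c\),
over the primes \(s\le b\), have greatest common divisor one. An integer
combination of these equations, with coefficients computed by the extended
Euclidean algorithm, gives \(\chi\in\GapP\).
\end{proof}

\section{Tensors, lattices and rings}

\begin{proof}[Tensors and lattices]
Let \(T,T'\) be arrays of format \(n_1\times\cdots\times n_d\) over
\(\F_{p^e}\), with all entries listed. Restricting scalars and using
diagonal blocks embeds \(\prod_i\GL_{n_i}(\F_{p^e})\) in \(\GL_n(\F_p)\),
where \(n=e\sum_in_i\). We can recognise the image and compute its action on
arrays in polynomial time. Let \(H\) be the stabiliser of \(T\), and let
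\(C\) consist of the elements sending \(T\) to \(T'\). This is a matrix coset
problem, so it is in \(\SPP\). The field may also be part of the input,
provided \(p\) is written in unary.

For lattices, let \(A,B\) be positive definite rational \(n\times n\)
matrices. Define subsets of \(\GL_n(\Z)\) by
\[
    H_0=\{U:U^{\mathsf T}AU=A\},\qquad C_0=\{U:U^{\mathsf T}BU=A\}.
\]
The set \(C_0\) is empty or a left coset of \(H_0\). If \(u\) is the \(j\)th
column of a member of \(C_0\), the Cauchy--Schwarz inequality gives
\[
          u_i^2\le(B^{-1})_{ii}\,u^{\mathsf T}Bu=(B^{-1})_{ii}A_{jj}.
\]
The same bound with \(B=A\) applies to \(H_0\). Both sets are therefore
finite, and their members have polynomial bit length.

Let \(H\) and \(C\) be their images modulo three. The kernel of
\(\GL_n(\Z)\to\GL_n(\F_3)\) is torsion-free \citep{Minkowski}. Reduction is
thus injective on the finite group \(H_0\), and hence on \(C_0\). A matrix
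over \(\F_3\) has at most one lift in either set, so membership in \(H\) and
\(C\) is feasible by the lemma on unique witnesses. We have a matrix coset
problem with \(p=3\).
\end{proof}

The argument for tensors applies to any polynomial-time action of a
recognisable subgroup of \(\GL_n(\F_p)\). It covers isomorphism of algebras
and equivalence of polynomials of fixed degree, as well as the actions of
orthogonal, symplectic and unitary groups on tensors.

A finite ring is given by a basis of its additive group, the orders of the
basis elements, and the structure constants. \citet{KS} placed isomorphism
of such rings in \(\mathrm{NP}\cap\mathrm{coAM}\).

\begin{namedcorollary}[Finite rings]
Isomorphism of finite rings is low for \(\PP\) and lies in \(\ModP\) for
every \(k\ge2\). It is in \(\SPP\) when the primes dividing the order of the
ring are polynomially bounded.
\end{namedcorollary}
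\begin{proof}
Encode a map by the images of the basis elements. The automorphisms of the
first ring and its isomorphisms onto the second then define a coset
problem. This gives lowness.

For the other statements, first suppose both rings have order a power of
\(p\). Reject if their additive groups are not isomorphic. Otherwise
identify both with \(M=\bigoplus_{i=1}^n\Z/p^{a_i}\Z\), with generators
\(x_1,\ldots,x_n\) and all \(a_i\ge1\). The ring automorphisms form a
subgroup \(H_0\le\operatorname{Aut}(M)\). The isomorphisms form a set
\(C_0\) that is empty or a left coset. Let \(H\) and \(C\) be their images in
\(\GL(M/pM)=\GL_n(\F_p)\). It remains to test membership in these images.

Put \(J_t=\operatorname{Hom}(M,p^tM)\). The kernel of reduction is
\(K=1+J_1\). For \(t\ge1\), the quotient \((1+J_t)/(1+J_{t+1})\) is
isomorphic to the \(\F_p\)-space \(J_t/J_{t+1}\). This space has a basis of
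the maps that send one \(x_j\) to \(p^tx_i\) and the other generators to
zero, where \(a_i-a_j\le t<a_i\). Adding the identity to these maps and
listing them by decreasing \(t\) gives a \(p\)-sequence for \(K\).

A matrix in \(\GL_n(\F_p)\) lifts to \(\operatorname{Aut}(M)\) exactly when
its \((i,j)\) entry is zero whenever \(a_i>a_j\). Reading the entries as
integers then gives a lift \(g\). The intersection lemma decides whether
\(gK\) meets \(H_0\) or \(C_0\). We therefore have a matrix coset problem.

For general rings, factor the additive orders and split each ring into its
primary components. The rings are isomorphic exactly when corresponding
components are. Multiplying the characteristic functions of the component
problems gives the \(\SPP\) bound. For a prime \(s\mid k\), multiplying their
functions \(\Phi_s\) gives a \(\GapP\) function that is nonzero modulo \(s\)
exactly on isomorphic pairs. The \(\ModP\) bound follows as before.
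\end{proof}

The same reduction modulo \(p\) applies to tensors over \(\Z/p^e\Z\), as
studied by \citet{GQSS}. Take \(M\) to be the direct sum of the modules on
which the changes of basis act.

\section{What remains in large characteristic}

When \(p\) is written in binary, we have shown that tensor isomorphism is
low for \(\PP\) and lies in every \(\ModP\). We have not shown that it is in
\(\SPP\). The proof uses the bound on \(p\) to treat \(p\) as a small prime
and to find primitive elements. We do not know a feasible way to find a
primitive root modulo a large prime.

For graphs, \citet{AK} also compute generators of the automorphism group
with an \(\SPP\) oracle. Our formulas sum over the Sylow subgroups of \(H\)
without selecting one. Even for tensors over \(\F_2\), we leave open whether
such an oracle suffices to compute the number of automorphisms or to find
an isomorphism.

\end{document}
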